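# Primitives of linear growth and universal groups with quadratic homological Dehn function

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

By Stokes' formula, the growth of primitives of bounded forms gives lower bounds for the Dehn function. We ask how much of a group is seen by this method, and by homological fillings in general. The problem arises in three settings; definitions are in section 1.

1) *Forms on a universal covering.* Let $M$ be a closed Riemannian manifold. Gromov's cofilling function ([Gr], chap. 5) measures the growth of primitives of bounded exact $2$-forms on $\widetilde M$. Sikorav [Si2] proved that it is equivalent to $\mathbb RFA(R)/R$, where $\mathbb RFA$ is the real filling area function. It is bounded exactly when $\pi_1M$ is hyperbolic (see [Min]). The next case is linear growth, as in Euclidean space.

**Question 1.** *Assume that every bounded exact $2$-form on $\widetilde M$ has a primitive of linear growth. Is the word problem of $\pi_1M$ solvable?*

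2) *Fillings by surfaces.* The homological Dehn function $FA$ is defined by filling loops with integer $2$-chains instead of discs.

**Question 2** ([BKS], Question 1.1; see also [Ge]). *If a finitely presented group has a recursively bounded homological Dehn function, is its word problem solvable?*

3) *Real and integer fillings.* Gromov stated the comparison above with $FA$ in place of $\mathbb RFA$, and [Si2] records their equivalence as an old problem. Li and Manin [LM] showed that they can differ.

**Question 3.** *Does a quadratic bound on $\mathbb RFA$ give any recursive bound on $FA$?*

All three answers are negative. Our main result says that a quadratic homological Dehn function puts no restriction at all on subgroups.

**Theorem 1.** *Every finitely generated group $H$ is an undistorted subgroup of a group $\Gamma$ of type $FP_\infty$ such that*

*(i) $FA_\Gamma(n)\simeq\mathbb RFA_\Gamma(n)\simeq n^2$;*

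*(ii) for every $q$, the homological filling function $FV^q_\Gamma$ is bounded by a polynomial.*

*If $H$ is recursively presented, $\Gamma$ can be chosen finitely presented, and is then of type $F_\infty$.*

**Corollary 1.** *There is a group $\Gamma_0$ of type $F_\infty$ which satisfies (i) and (ii) and contains every finitely presented group. In particular, its word problem is unsolvable and its Dehn function has no recursive bound.*

**Corollary 2.** *Let $M$ be a closed Riemannian manifold with $\pi_1M=\Gamma_0$, and let $o\in\widetilde M$. There is a constant $C$ such that every exact $2$-form $\omega$ on $\widetilde M$ with $\|\omega\|\le1$ has a smooth primitive with*
$$\|\tau(y)\|\le C(1+d(o,y)).$$
*If $\widetilde M$ is $(q-1)$-connected, every bounded exact $q$-form has a primitive of polynomial growth.*

A variant of the construction answers Question 3.

**Theorem 2.** *For every prime $p$ there is a finitely presented group in which $p$ times any loop of length $n$ bounds an integer chain of area $O(n^2)$, and $\mathbb RFA(n)\simeq n^2$, while $FA$ has no recursive bound.*

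It is also asked in [BKS] whether every real number $\ge2$ is the exponent of a homological Dehn function. Theorem 1 gives a partial answer.

**Theorem 3.** *For every real $\kappa>3$ there is a group of type $FP_\infty$ with $FA(n)\simeq n^\kappa$.*

**Remark.** The exponent $2$ in Theorem 1 is optimal, already for $H=\mathbb Z^2$ (Lemma 1). We make no such claim for the polynomials in (ii).

The closest earlier results are the following.

- Abrams, Brady, Dani and Young [ABDY] found finitely presented groups with $FA\preceq n^5$ and Dehn function at least exponential.
- Brady, Kropholler and Soroko [BKS] found groups of type $FP_2$, not finitely presented, with $FA\simeq n^4$ and unsolvable word problem.
- Embeddings into groups of type $F_\infty$ and $FP_\infty$, without bounds on fillings, were obtained recently by OpenAI [OAI] and by Bartholdi and Mikhailov [BM].

For discs the situation is very different: a finitely generated group embeds in a group with polynomial Dehn function if and only if its word problem is in NP [BORS].

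**Method.** From [OAI] and [BM] we take the use of an ascending HNN extension whose endomorphism $\varphi$ is killed by relations between commuting copies. This idea descends from the mitoses of [BDH]. Such an extension usually distorts its base exponentially, which destroys any good estimate. The new step is to make $\varphi$ also *conjugate to its own square*. Endomorphisms with this property are governed by Thompson's group $F$ [FH], and Guba's quadratic inequality for $F$ [Gu] then controls the extension.

**Contents**

1. Filling invariants. Admissible endomorphisms
2. The quadratic inequality
3. Cycles of higher dimension
4. Construction of admissible endomorphisms
5. Answer to Questions 1 and 2
6. Answer to Question 3
7. Exponents of homological Dehn functions

## 1. Filling invariants. Admissible endomorphisms

**Filling area.** Let $\Gamma$ be generated by a finite set $S$, with word length $|\gamma|=|\gamma|_\Gamma$. A *relation* is a word which is trivial in $\Gamma$. Given a finite set $\mathcal R$ of relations, let $X(S,\mathcal R)$ be the Cayley graph with one $2$-cell for each element of $\Gamma\times\mathcal R$. The path from $1$ labelled by a word $w$ defines a $1$-chain $I_w$, and $I_{ww'}=I_w+\overline wI_{w'}$.

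For an integer $1$-cycle $z$, let ${\rm Area}(z)\le\infty$ be the least $\ell_1$-norm of an integer $2$-chain with boundary $z$. The group is of type $FP_2$ when $\mathcal R$ can be chosen so that all areas are finite. In that case
$$FA_\Gamma(n)=\sup\{{\rm Area}(z)\mid |z|_1\le n\}.$$
Allowing real $2$-chains defines $\mathbb RFA_\Gamma$. Filling $(q-1)$-cycles by $q$-chains, in a free $\mathbb Z\Gamma$-resolution of $\mathbb Z$ with finite bases in degrees $\le q$, defines $FV^q_\Gamma$.

We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$, the filling functions do not depend on the choices. An integer cycle $z$ is a sum of translates of cycles $I_w$ of total length $|z|_1$. So a bound $Cn^\kappa$ with $\kappa\ge1$ need only be checked on relations.

We say that $w$ is changed into $w'$ *at cost* $N$ if $w'w^{-1}$ is freely equal to a product of at most $N$ conjugates of elements of $\mathcal R^{\pm1}$. Then ${\rm Area}(I_w-I_{w'})\le N$.

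The following lower bound is standard.

**Lemma 1.** *If a group of type $FP_2$ contains an undistorted $\mathbb Z^2$, then $\mathbb RFA(n)\succeq n^2$.*

**Proof.** Put the generators of $\mathbb Z^2$ in $S$, and extend the two coordinates to Lipschitz functions $f_1,f_2$ on the group. Give the edge $(\gamma,\gamma s)$ the value
$$\tfrac12\big(f_1(\gamma)+f_1(\gamma s)\big)\big(f_2(\gamma s)-f_2(\gamma)\big).$$
The sum along a loop is unchanged when a constant is added to $f_1$, so it is bounded on boundaries of $2$-cells. It equals $n^2$ on the square of side $n$. ∎

**Admissible endomorphisms.** Let $\varphi$ be an endomorphism of a group $G$. Its *conjugates* are the maps $\varphi_s(g)=s\varphi(g)s^{-1}$, $s\in G$. If two homomorphisms $\alpha,\beta$ have commuting images, their pointwise product $\alpha\cdot\beta$ is a homomorphism.

Let $\mathcal K(\varphi)$ be the abelian group with one generator $\langle\alpha\rangle$ for each conjugate $\alpha$ of $\varphi$, and with the relations
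$$\langle\alpha\cdot\beta\rangle=\langle\alpha\rangle+\langle\beta\rangle$$
whenever $\alpha,\beta$ have commuting images and $\alpha,\beta,\alpha\cdot\beta$ are all conjugates of $\varphi$.

For an integer $m\ge1$, we call $\varphi$ *$m$-admissible* if it is injective and

(a) $\varphi\circ\varphi=\varphi_x$ for some $x\in G$;

(b) $m\langle\varphi\rangle=0$ in $\mathcal K(\varphi)$.

Condition (b) means that there is an identity
$$m\langle\varphi\rangle=\sum_{(\alpha,\beta)\in\mathcal T}n_{\alpha,\beta}\big(\langle\alpha\cdot\beta\rangle-\langle\alpha\rangle-\langle\beta\rangle\big)\tag{1}$$
in the free abelian group on the conjugates, where $\mathcal T$ is a finite set of such pairs and $n_{\alpha,\beta}\in\mathbb Z$.

**Theorem 4.** *Let $\varphi$ be an $m$-admissible endomorphism of a finitely generated group $G$, and let*
$$\Gamma=G*_\varphi=\langle G,t\mid tgt^{-1}=\varphi(g),\ g\in G\rangle.$$

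*(i) For suitable finite $S,\mathcal R$, one has ${\rm Area}(mz)\le C|z|_1^2$ for every integer $1$-cycle $z$.*

*(ii) If $m=1$, then $\Gamma$ is of type $FP_\infty$ and every $FV^q_\Gamma$ is bounded by a polynomial.*

Nothing is assumed about the relations of $G$. The proof occupies sections 2 and 3. Both parts use the following consequence of (a).

**Lemma 2.** *There is a homomorphism $\psi:\Gamma\to G$ with $\psi|G=\varphi$ and $\psi(t)=x$. Hence $|\varphi(g)|_G\le C|g|_\Gamma$ for all $g\in G$.*

**Proof.** The defining relation $tgt^{-1}=\varphi(g)$ is sent to $x\varphi(g)x^{-1}=\varphi(\varphi(g))$, which is (a). The inequality holds because $\psi$ is Lipschitz. ∎

## 2. The quadratic inequality

Let $A$ be a finite generating set of $G$ containing $x$, and let $S=A\sqcup\{t\}$. For each endomorphism $\alpha$ occurring in (1) and each $a\in A$, choose a word $\alpha(a)$ in $A$ representing the image of $a$. Substitution defines $\alpha(u)$ for every word $u$ in $A$.

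**Normal forms.** Using $tg=\varphi(g)t$ and $gt^{-1}=t^{-1}\varphi(g)$, one writes any $\gamma\in\Gamma$ as $t^{-i}gt^j$ with $i,j\ge0$ and $i+j\le|\gamma|$. Then $|g|_\Gamma\le2|\gamma|$ and $\gamma=t^{-i-1}\varphi(g)t^{j+1}$. By Lemma 2, $\gamma$ is represented by a word
$$\nu(\gamma)=t^{-k}u\,t^{l},\qquad u\text{ a word in }A,$$
of length $O(|\gamma|)$. We take $\nu(1)$ empty.

**The relators.** Put $c_j=t^{-j}(x^{-1}t)t^j$. By (a), $c_0$ commutes with $\varphi(G)$. Hence $c_1$ commutes with $t^{-1}\varphi(G)t=G$. We may therefore let $\mathcal R$ consist of the following relations, where $a,b\in A$, $(\alpha,\beta)\in\mathcal T$ and $s\in S^{\pm1}$:

- (R1) $tat^{-1}=\varphi(a)$;
- (R2) $[c_0,txt^{-1}]=[c_0,t^2xt^{-2}]=1$;
- (R3) $[c_0,\varphi(a)]=[c_1,\varphi(a)]=1$;
- (R4) $[\alpha(a),\beta(b)]=1$ and $(\alpha\cdot\beta)(a)=\alpha(a)\beta(a)$;
- (R5) $s=\nu(s)$.

**Lemma 3.** *If $u$ is a relation in the letters of $A$, then ${\rm Area}(mI_u)=O(|u|^2)$.*

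**Proof.** Let $(\alpha,\beta)\in\mathcal T$. By (R4), $(\alpha\cdot\beta)(u)$ is changed into $\alpha(u)\beta(u)$ at cost $O(|u|^2)$. Since $\alpha(u)$ is a relation, the chain of the last word is $I_{\alpha(u)}+I_{\beta(u)}$. Applying the linear map $\langle\alpha\rangle\mapsto I_{\alpha(u)}$ to (1), we get ${\rm Area}(mI_{\varphi(u)})=O(|u|^2)$. Finally, (R1) gives ${\rm Area}(tI_u-I_{\varphi(u)})\le|u|$. ∎

**Lemma 4.** *Let $u$ be a word in $A$ and let $k\ge0$. Then $t^{k+1}ut^{-k-1}$ is changed into $x^k\varphi(u)x^{-k}$ at cost $O((k+|u|)^2)$.*

**Proof.** The relators (R2) form the usual finite presentation of Thompson's group $F$, with standard generators $t^{-1},x^{-1}$. In $F$, the element $c_0$ commutes with $t^jxt^{-j}$ for every $j\ge1$ ([CFP], §3). Equivalently, $x$ commutes with $c_j$ for $j\ge1$. Thus
$$c_0^{-1}c_jc_0=t^{-1}xc_jx^{-1}t=c_{j+1}\qquad(j\ge1).$$
For $k\ge1$ we deduce the following identity in $F$:
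$$x^{-k}t^k=(c_0t^{-1})^kt^k=c_0c_1\cdots c_{k-1}=c_0(c_1c_0^{-1})^{k-1}c_0^{k-1}.$$
Call the last word $v_k$. Its length is $O(k)$. Guba [Gu] proved that the Dehn function of $F$ is quadratic, so $t^k$ is changed into $x^kv_k$ at cost $O(k^2)$.

By (R1), $t^{k+1}ut^{-k-1}$ is changed into $t^k\varphi(u)t^{-k}$ at cost $|u|$. This settles the case $k=0$. For $k\ge1$, change this word into $x^kv_k\varphi(u)v_k^{-1}x^{-k}$. Since $v_k$ is a word in $c_0,c_1$, (R3) moves it across $\varphi(u)$ at cost $O(k|u|)$. ∎

**Proof of Theorem 4 (i).** Put $J(\gamma,\gamma')=\gamma I_{\nu(\gamma^{-1}\gamma')}$, and consider the cycle
$$\Delta(\gamma,\gamma',\gamma'')=J(\gamma,\gamma')+J(\gamma',\gamma'')-J(\gamma,\gamma''),$$
where the three points are at mutual distance at most $D$, with $D\ge1$. It is a translate of $I_w$ for a relation
$$w=t^{i_0}u_1t^{i_1}u_2t^{i_2}u_3t^{i_3}$$
of length $O(D)$. Here the $u_j$ are words in $A$, and $\sum i_j=0$.

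Let $N=|w|+1$. Then $t^Nwt^{-N}$ is freely equal to a product of three words $t^{k_j+1}u_jt^{-k_j-1}$ with $0\le k_j\le2N$. By Lemma 4, it is changed at cost $O(D^2)$ into a relation of length $O(D)$ in the letters of $A$. Lemma 3 now gives
$${\rm Area}\big(m\Delta(\gamma,\gamma',\gamma'')\big)=O(D^2).$$

We finish by dyadic subdivision, as in [Gr]. Let $\gamma_0,\dots,\gamma_n=\gamma_0$ be the vertices of a loop. Repeating the last vertex, we may assume $n=2^r$. By (R5), the loop differs from $\sum_iJ(\gamma_i,\gamma_{i+1})$ by a cycle of area at most $n$. This sum equals
$$\sum_{j=1}^r\ \sum_{0\le i<2^{r-j}}\Delta\big(\gamma_{i2^j},\gamma_{i2^j+2^{j-1}},\gamma_{(i+1)2^j}\big).$$
So $m$ times the loop has area $O\big(n+\sum_j2^{r-j}4^j\big)=O(n^2)$. ∎

## 3. Cycles of higher dimension

In this section $m=1$. We follow the homological scheme of [OAI], with coefficients of polynomial growth (compare [JR]). Lemma 2 is what allows these coefficients.

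**Polynomial families.** Let $\Lambda$ be a finitely generated group. Its homogeneous complex $C_*(\Lambda)$ has as basis the simplices $\sigma=(\lambda_0,\dots,\lambda_k)$. Put
$$\Big\|\sum n_\sigma\sigma\Big\|=\sum|n_\sigma|(1+|\lambda_0|).$$
A *polynomial family* is a family of $k$-chains $(z_{n,i})_{n,i\in\mathbb N}$ whose simplices have uniformly bounded diameter, and such that $\sup_i\|z_{n,i}\|$ is bounded by a polynomial in $n$. By renumbering, $i$ may range over any countable set.

The polynomial families of $0$-chains form a right $\mathbb Z\Lambda$-module $\mathcal P(\Lambda)$. The complex of all polynomial families is $\mathcal P(\Lambda)\otimes_\Lambda C_*(\Lambda)$. Its homology
$$\mathcal H_k(\Lambda)=H_k(\Lambda;\mathcal P(\Lambda))$$
is functorial in $\Lambda$. For a subgroup $L$, the families in which each simplex lies in a left coset of $L$ compute $H_*(L;\mathcal P(\Lambda))$.

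A polynomial family of $0$-chains with coefficient sums zero is a boundary, as one sees by joining each vertex to $1$ with a geodesic.

**Lemma 5.** *Let $k\ge1$, and assume $\mathcal H_j(\Lambda)=0$ for $0<j<k$. If $\alpha,\beta:\Lambda\to G$ have commuting images, then $(\alpha\cdot\beta)_*=\alpha_*+\beta_*$ on $\mathcal H_k(\Lambda)$.*

**Proof.** Let $L=1\times\Lambda$ and $\mathcal P=\mathcal P(\Lambda\times\Lambda)$. A cycle for $H_j(L;\mathcal P)$ has the form
$$z_{n,i}=\sum_\lambda\{\lambda\}\times z_{n,i,\lambda}.\tag{2}$$
The $z_{n,i,\lambda}$ form a polynomial family of cycles in $\Lambda$. The number and the lengths of the $\lambda$ which occur are polynomially bounded in $n$. Filling this family shows that $H_j(L;\mathcal P)=0$ for $0<j<k$. In the same way, the first projection identifies $H_0(L;\mathcal P)$ with $\mathcal P(\Lambda)$.

The Hochschild–Serre spectral sequence therefore gives an exact sequence
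$$H_k(L;\mathcal P)\longrightarrow\mathcal H_k(\Lambda\times\Lambda)\xrightarrow{\ {\rm pr}_{1*}\ }\mathcal H_k(\Lambda).$$
Move each term of (2) to $\{1\}\times z_{n,i,\lambda}$ by prisms along a geodesic from $\lambda$ to $1$. These prisms add up to a polynomial family. Hence $\ker{\rm pr}_{1*}\subset{\rm im}\,i_{2*}$, where $i_1,i_2$ are the inclusions of the factors.

Let $\delta$ be the diagonal map and let $u\in\mathcal H_k(\Lambda)$. Then $\delta_*u-i_{1*}u=i_{2*}v$ for some $v$. Applying ${\rm pr}_{2*}$ gives $v=u$, since $\mathcal H_k(1)=0$. Thus $\delta_*=i_{1*}+i_{2*}$. Now compose with $(\lambda,\lambda')\mapsto\alpha(\lambda)\beta(\lambda')$. ∎

**Proposition 1.** *$\mathcal H_k(\Gamma)=0$ for every $k\ge1$.*

**Proof.** Assume this in degrees $0<j<k$. For $1\le j\le k$, Lemma 5 shows that $\langle\alpha\rangle\mapsto(\alpha\circ\psi)_*$ defines a homomorphism
$$\mathcal K(\varphi)\to{\rm Hom}(\mathcal H_j(\Gamma),\mathcal H_j(G)).$$
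By (b), $(\varphi\circ\psi)_*=0$. Restricting to $G$, we find that $\varphi^2$ induces zero on $\mathcal H_j(G)$.

Write $M_j=H_j(G;\mathcal P(\Gamma))$. The exact sequence of the HNN extension ([Br1], VII.9) is
$$M_k\xrightarrow{1-T}M_k\longrightarrow\mathcal H_k(\Gamma)\longrightarrow M_{k-1}\xrightarrow{1-T}M_{k-1},$$
where $T(\gamma\sigma)=\gamma t^{-1}\varphi(\sigma)$ for $\gamma\in\Gamma$ and $\sigma$ a simplex of $G$.

Split a cycle for $M_j$ along the cosets of $G$:
$$z_{n,i}=\sum_\gamma\gamma\,z_{n,i,\gamma},\qquad z_{n,i,\gamma}\in C_j(G),$$
choosing each representative $\gamma$ among the vertices of $z_{n,i}$. The vertices of the $z_{n,i,\gamma}$ have polynomially bounded length in $\Gamma$, and their simplices fall into finitely many $G$-orbits. By Lemma 2, the cycles $\varphi(z_{n,i,\gamma})$ form a polynomial family *for the word length of $G$*.

For $1\le j\le k$, it follows that the $\varphi^3(z_{n,i,\gamma})$ bound a polynomial family $b_{n,i,\gamma}$ in $G$. Then the chains $\sum_\gamma\gamma t^{-3}b_{n,i,\gamma}$ form a polynomial family with boundary $T^3z$. So $T^3=0$ on $M_j$, and $1-T$ is bijective there.

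For $k=1$ we also need $1-T$ to be injective on $M_0$. Suppose that $T$ fixes the class of $z$. The image of each $z_{n,i}$ in $\mathbb Z[\Gamma/G]$ is then fixed by $\gamma G\mapsto\gamma t^{-1}G$. This map lowers the exponent sum of $t$, so the image is zero. Each $z_{n,i,\gamma}$ thus has coefficient sum zero, and the family $\varphi(z_{n,i,\gamma})$ is a boundary in $G$. Hence $[z]=T[z]=0$. ∎

**Proof of Theorem 4 (ii).** Fix $k\ge1$ and $D\ge1$. Let $(z_{n,i})_i$ list all $k$-cycles with $\|z\|\le n$ whose simplices have diameter at most $D$. By Proposition 1 this family is a boundary. So there is $N$ such that every $k$-cycle $z$ with simplices of diameter $\le D$ bounds a chain $b$ with simplices of diameter $\le N$ and
$$\|b\|\le(2+\|z\|)^N.\tag{3}$$
The same holds for $0$-chains of sum zero.

Filter the acyclic complex $C_*(\Gamma)$ by the diameter of simplices. Each stage is finitely generated over $\mathbb Z\Gamma$ in each degree, and each of its reduced homology groups dies in a later stage. By Brown's criterion ([Br2], Theorem 2.2), $\Gamma$ is of type $FP_\infty$.

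Let $F_*$ be a free resolution with finite bases in degrees $\le q$, and define $\|\cdot\|$ on these modules in the same way. Choose equivariant comparison maps $f:F_*\to C_*(\Gamma)$ and $g:C_*(\Gamma)\to F_*$, and an equivariant homotopy $1-gf=\partial h+h\partial$. Equivariant maps between finitely generated free modules are bounded for $\|\cdot\|$. If $z$ is a cycle and $fz=\partial b$, then $z=\partial(gb+hz)$. Thus (3) holds for reduced cycles of degree $<q$ in $F_*$, with another $N$.

Finally, call two elements of the $\mathbb Z$-basis of $F_{q-1}$ adjacent if their boundaries share a basis element. The connected components of a cycle are cycles, and their $\ell_1$-norms add. Each component $z$ has a translate with $\|z\|=O(|z|_1^2)$. So (3) gives a polynomial bound on $FV^q_\Gamma$. ∎

## 4. Construction of admissible endomorphisms

Let $W$ be an $\mathbb F_p$-vector space of countably infinite dimension. Let $\mathcal E$ be the set of projectors of $W$ whose image and kernel both have infinite dimension. A map $\mu$ from $\mathcal E$ to an abelian group is *additive* if $\mu(e+e')=\mu(e)+\mu(e')$ whenever $ee'=e'e=0$ and $e,e',e+e'\in\mathcal E$.

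The next lemma and its proof are, up to notation, those of [OAI], section 3.

**Lemma 6.** *If $\mu$ is additive, then $p\mu=0$.*

**Proof.** We first show that $p\mu(e)=p\mu(e')$ for $e,e'$ as above. Write $W=\mathbb F_p^3\otimes W'$ so that $e,e'$ are the first two coordinate projectors. For a column $u$ and a row $f$ with $fu=1$, let $\mu(u,f)$ be the value of $\mu$ on $uf\otimes1$.

Fix $f\ne0$ and a nonzero $v\in\ker f$. On the affine plane $fu=1$, put $D(u)=\mu(u+v,f)-\mu(u,f)$. If a row $g$ satisfies $gu=0$ and $gv=1$, then
$$uf+vg=(u+v)f+v(g-f)$$
gives two orthogonal decompositions of one projector of rank two. So $D(u)=\mu(v,g)-\mu(v,g-f)$.

If $u'-u\notin\mathbb F_pv$, then $u,u',v$ is a basis. The same $g$ then serves for $u$ and $u'$, so $D(u)=D(u')$. Two points on a line parallel to $v$ can be compared with a third point off that line. Thus $D$ is constant, and summing along such a line gives $pD=0$.

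So $p\mu(u,f)$ is independent of $u$ for fixed $f$. By transposition, it is independent of $f$ for fixed $u$. With $(u_i),(f_i)$ the standard dual bases, the sequence
$$(u_1,f_1),\quad(u_1+u_2,f_1),\quad(u_1+u_2,f_2),\quad(u_2,f_2)$$
gives $p\mu(e)=p\mu(e')$.

Given $e$, now choose $e',e''\in\mathcal E$ so that the three are mutually orthogonal with sum in $\mathcal E$. Then $p\mu(e)=p\mu(e'+e'')=p\mu(e')+p\mu(e'')=2p\mu(e)$. ∎

It remains to obtain (a) and (b) together. We use the action of an infinite symmetric group on a set large enough to absorb all the constructions involved.

**Proposition 2.** *Let $H$ be finitely generated. There are a group $Q\supset H$, a subadditive function $\|\cdot\|:Q\to\mathbb N$ and a $1$-admissible endomorphism $\varphi$ of $Q$ such that $\|\varphi(h)\|=|h|_H$ for $h\in H$.*

**Proof.** Let $\Omega=H\times\mathbb N\times\mathbb N$, with the *height* $\ell(h,i,j)=|h|_H+i$. Each height is taken infinitely often. Let $\Sigma$ be the group of all permutations of $\Omega$, and let $\Sigma_B$ be the pointwise stabilizer of $B\subset\Omega$.

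*1) Tame sets.* Consider countable $\Sigma$-sets $Y$ with a height function $\ell:Y\to\mathbb N$. Isomorphisms and embeddings must preserve both the action and the height. Call $Y$ *tame* if for every $y\in Y$ there are a finite $B\subset\Omega$ and $n\in\mathbb N$ such that $\Sigma_B$ fixes $y$ and
$$\ell(gy)=\max\big(\{n\}\cup\ell(gB)\big)\qquad\text{for all }g\in\Sigma.\tag{4}$$
We call $(B,n)$ *data* for $y$. Examples of tame orbits are $\Omega$ itself and a fixed point of any height.

The subgroup $\Sigma_B$ has countable index and finitely many double cosets. Hence only finitely many subgroups contain it. A tame orbit is determined by $B$, $n$ and the stabilizer of $y$, so there are only countably many tame orbits up to isomorphism.

Let $\Xi$ be the disjoint union of countably infinitely many copies of each of them. Counting orbits of each type gives:

$(*)$ *A tame set which contains a copy of $\Xi$ is isomorphic to $\Xi$.*

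Each height occurs infinitely often in $\Xi$, so there is a height-preserving bijection from $\Xi$ to $\Omega$. It turns the action on $\Xi$ into a homomorphism $\varphi:\Sigma\to\Sigma$. Since $\Xi$ contains the orbit $\Omega$, there is a height-preserving injection $j:\Omega\to\Omega$ with
$$j\circ g=\varphi(g)\circ j\qquad(g\in\Sigma).\tag{5}$$
In particular $\varphi$ is injective.

*2) The square of $\varphi$.* Let $y\in\Omega$ have data $(B,n)$ for the action $\varphi$, and let each $b\in B$ have data $(B_b,n_b)$ for the same action. If $g$ fixes $\bigcup_bB_b$ pointwise, then $\varphi(g)\in\Sigma_B$, so $\varphi^2(g)$ fixes $y$. Applying (4) twice, we see that the set $\bigcup_bB_b$ and the maximum of $n$ and the $n_b$ are data for $y$ for the action $\varphi^2$. So this action is tame.

Replacing $g$ by $\varphi(g)$ in (5) shows that this action contains a copy of $\Xi$. By $(*)$, $\varphi^2=\varphi_x$ for a height-preserving permutation $x$.

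*3) Commuting conjugates.* Fix a prime $p$. Let $Y$ be the set of finitely supported maps $y:\Xi\to W$. Define $\ell(y)$ as the largest height in the support of $y$, with $\ell(0)=0$. The group $\Sigma$ acts on $Y$ through $\Xi$, and ${\rm End}(W)$ acts on the values. For $e\in\mathcal E$, define an action of $\Sigma$ on $Y$ by
$$\alpha_e(g)y=g(ey)+(1-e)y.$$
The two terms take values in complementary subspaces, so the support of $\alpha_e(g)y$ is
$$g\,{\rm supp}(ey)\cup{\rm supp}((1-e)y).$$
Let $(B_\xi,n_\xi)$ be data for the points $\xi\in{\rm supp}(ey)$. Then $\bigcup B_\xi$ and the maximum of the $n_\xi$ and $\ell((1-e)y)$ are data for $y$. So $\alpha_e$ is tame.

For a fixed nonzero $v\in eW$, the maps equal to $v$ at one point and to $0$ elsewhere form a copy of $\Xi$. By $(*)$, each $(Y,\alpha_e)$ is isomorphic to $\Xi$.

Choose $e_0\in\mathcal E$ and identify $Y$ with $\Omega$, preserving heights, so that $\alpha_{e_0}=\varphi$. Every $\alpha_e$ is then conjugate to $\varphi$ by a height-preserving permutation. For orthogonal $e,e'$ with sum in $\mathcal E$, the images of $\alpha_e$ and $\alpha_{e'}$ commute and $\alpha_{e+e'}=\alpha_e\cdot\alpha_{e'}$.

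*4) Conclusion.* Put $\|g\|=\sup_{\xi\in\Omega}|\ell(g\xi)-\ell(\xi)|$, and let $Q=\{g\in\Sigma\mid\|g\|<\infty\}$. This group contains all the conjugating elements found above. It contains $H$, acting by left multiplication on the first factor, and $\|h\|=|h|_H$. Formula (4) gives $\|\varphi(g)\|\le\|g\|$, and (5) gives the opposite inequality.

Thus $\varphi$ restricts to an injective endomorphism of $Q$ which satisfies (a). Lemma 6, applied to $e\mapsto\langle\alpha_e|Q\rangle$, gives $p\langle\varphi\rangle=0$ in $\mathcal K(\varphi|Q)$. The map $\varphi$ was defined independently of $p$. Taking $p=2$ and $p=3$ gives $\langle\varphi\rangle=0$. ∎

Condition (a) also lets us pass to a finite presentation.

**Proposition 3.** *Let $\varphi$ be an $m$-admissible endomorphism of a group $Q$, and let $H\subset Q$ be finitely generated. There is a finitely generated group $G\supset H$ with an $m$-admissible endomorphism $\varphi'$, such that $\Gamma=G*_{\varphi'}$ has the following properties.*

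*(i) There is a homomorphism $\rho:\Gamma\to Q$ with $\rho(h)=\varphi(h)$ for $h\in H$.*

*(ii) If $H$ is finitely presented, so is $\Gamma$.*

**Proof.** Let $\varphi_{s_0},\dots,\varphi_{s_r}$ be the distinct conjugates occurring in (1), with $s_0=1$. Let $A_0$ be an alphabet consisting of finitely many generators of $H$ and of letters $x,s_1,\dots,s_r$. Let $A$ contain two letters $a,a'$ for each $a\in A_0$.

On the free group on $A$, define an endomorphism $f$ and a homomorphism $\pi$ to $Q$ by
$$f(a)=a',\quad f(a')=xa'x^{-1},\qquad\pi(a)=a,\quad\pi(a')=\varphi(a).$$
By (a), $\pi f=\varphi\pi$. Put $f_0=f$ and $f_i=s_if(\cdot)s_i^{-1}$. Let $R$ consist of defining relators of $H$ and of relators expressing, for all $a,b\in A$,
$$f^2(a)=xf(a)x^{-1},\qquad[f_i(a),f_j(b)]=1,\qquad f_k(a)=f_i(a)f_j(a).$$
Here $(i,j,k)$ runs over the triples with $(\varphi_{s_i},\varphi_{s_j})\in\mathcal T$ and $\varphi_{s_k}=\varphi_{s_i}\cdot\varphi_{s_j}$. Set
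$$U=\langle A\mid R\cup f(R)\rangle.$$

As homomorphisms from the free group to $U$, the maps $f^2$ and $xf(\cdot)x^{-1}$ agree on generators, so they are equal. Hence $f^2(R)$ is trivial in $U$, and $f$ induces an endomorphism of $U$. The three displayed identities then hold for all $a,b\in U$. Also $\pi$ kills $R$ and $f(R)$, so it is defined on $U$.

Let $G=U/\bigcup_n\ker f^n$, and let $\varphi'$ be the injective endomorphism induced by $f$. It satisfies (a). The substitution $\langle\varphi_{s_i}\rangle\mapsto\langle\varphi'_{s_i}\rangle$ in (1) proves (b).

Since $\varphi$ is injective, $\pi$ factors through $G$. The composite $H\to G\to Q$ is the inclusion, so $H$ embeds in $G$. For (i), take $\rho=\pi\psi$, with $\psi$ as in Lemma 2.

Finally, the relations $tat^{-1}=f(a)$ force each $\ker f^n$ to be trivial. Therefore
$$\Gamma=\langle A,t\mid R,\ f(R),\ tat^{-1}=f(a)\ (a\in A)\rangle,$$
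which proves (ii). ∎

## 5. Answer to Questions 1 and 2

**Proof of Theorem 1.** By Olshanskii's refinement [Ol1] of Higman's theorem [H], a finitely generated recursively presented group is an undistorted subgroup of a finitely presented group. In that case we may therefore assume $H$ finitely presented. In all cases, replace $H$ by $H\times\mathbb Z^2$.

Apply Propositions 2 and 3. For $h\in H$,
$$|h|_H=\|\varphi(h)\|=\|\rho(h)\|\le C|h|_\Gamma,$$
so $H$ is undistorted in $\Gamma$. Theorem 4 with $m=1$ gives type $FP_\infty$ and the upper bounds. Lemma 1 gives the lower bound. A finitely presented group of type $FP_\infty$ is of type $F_\infty$ ([Br1], VIII.7). ∎

**Proof of Corollary 1.** Take for $H$ a finitely presented group containing all finitely presented groups [H]. Some of these have unsolvable word problem, hence so does $\Gamma_0$. A recursive bound on the Dehn function would solve it. ∎

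**Proof of Corollary 2.** *Degree two.* Let $\eta$ be any primitive of $\omega$. Map a Cayley complex of $\Gamma_0$ equivariantly and piecewise smoothly to $\widetilde M$. A loop of length $L\ge1$ is homologous, through area $O(L)$, to the image of an edge loop of length $O(L)$. A loop of length $L\le1$ bounds area $O(L^2)$. So Theorem 1 and Stokes' formula give
$$\Big|\int_\gamma\eta\Big|\le C_0\,{\rm length}(\gamma)^2$$
for every piecewise smooth loop $\gamma$.

Put $r(y)=1+d(o,y)$. Following [Si2], section 4, we deduce
$$\Big|\int_\gamma\eta\Big|\le C_1\int_\gamma r\,ds.\tag{6}$$
Let $\gamma$ start at $y_0$ and have length $L$. If $L\le r(y_0)/2$, then $r\ge L$ on $\gamma$ and (6) is clear.

Otherwise, cut $\gamma$ into consecutive arcs $\gamma_0,\dots,\gamma_k$, with $k\ge1$. The arc $\gamma_i$ starts at $y_i$ and has length $r(y_i)/2$, except that the last one may be shorter. Joining the $y_i$ to $o$ by minimizing geodesics splits $\gamma$ into loops of length at most $3r(y_i)$. For $i<k$ we have $\int_{\gamma_i}r\,ds\ge r(y_i)^2/4$, and also $r(y_k)\le\frac32r(y_{k-1})$. This proves (6).

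Now define
$$f(y)=\inf_\gamma\int_\gamma(C_1r\,ds-\eta),$$
the infimum being over paths from $o$ to $y$. It is finite by (6). Concatenating paths shows that $f$ is locally Lipschitz and that $\|\eta+df\|\le C_1r$ almost everywhere. Mollifying in charts and using a partition of unity, we get a smooth $\tilde f$ with $\|\eta+d\tilde f\|\le C_1r+1$. Take $\tau=\eta+d\tilde f$.

*Degree $q$.* Lift a smooth triangulation of $M$. Its chain complex in degrees $\le q$ begins a free resolution, so (3) applies to it. Define a $\mathbb Z$-linear map $h$ on simplices $\sigma$ of dimension $<q$ by induction: $h\sigma$ is a filling of $\sigma-h\partial\sigma$ satisfying (3). For a vertex, fill instead its difference with a base vertex. Then $\|h\sigma\|$ is polynomially bounded in $d(o,\sigma)$.

If $\sigma$ is a $q$-simplex, $\sigma-h\partial\sigma$ is a cycle, so the exact form $\omega$ has integral zero on it. Hence $\sigma\mapsto\int_{h\sigma}\omega$ is a simplicial primitive of the integration cochain of $\omega$, and it has polynomial growth.

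By [Si1] (see also [Si2], section 8), $\omega$ then has a smooth primitive whose norm at $y$ is at most a constant times the sum of the maxima of $\|\omega\|$ and of this cochain on a ball of fixed radius around $y$. ∎

## 6. Answer to Question 3

We need the homological form of a classical corridor estimate (compare [BH], III.$\Gamma$.6).

**Lemma 7.** *Let $K=\langle k_1,\dots,k_r\rangle$ be a subgroup of a finitely generated group $B$, and let $B'=\langle B,s\mid[s,k_i]=1\rangle$. Take as relators the words $sk_is^{-1}k_i^{-1}$ and some relations of $B$. If a word $u$ in the generators of $B$ represents $k\in K$, then every $2$-chain over $\mathbb Z$ or $\mathbb F_p$ which fills $s^jus^{-j}u^{-1}$ involves at least $j|k|_K$ cells.*

**Proof.** Fix $0\le l<j$. The only cells containing an $s$-edge which starts in $s^lK$ are the commutator cells based in $s^lK$. Identify these $s$-edges with the vertices of the Cayley graph of $K$, and these cells with its edges. The filling restricts to a $1$-chain with boundary $\pm((k)-(1))$, so its support joins $1$ to $k$. The $j$ cosets $s^lK$ are distinct. ∎

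**Proof of Theorem 2.** Let $B$ be the product of two free groups of rank two. By [Mih], it has a finitely generated subgroup $K$ with undecidable membership problem. Let $H=B'$ be the finitely presented group of Lemma 7.

*1) A linear model.* Let $W,\mathcal E$ be as in section 4, and let $E={\rm End}(W)$. Let $Q\supset H$ be the group of units of the group ring $E[H]$. Fix an isomorphism $\theta:W\otimes W\to W$. For $e\in\mathcal E$, the formula
$$j_e(b)=\theta(e\otimes b)\theta^{-1}$$
defines an injective nonunital ring endomorphism of $E$. Extend it coefficientwise to $E[H]$, and put $\alpha_e(g)=1+j_e(g-1)$. These are injective endomorphisms of $Q$. For orthogonal $e,e'$ with sum in $\mathcal E$, their images commute and $\alpha_{e+e'}=\alpha_e\cdot\alpha_{e'}$.

All elements of $\mathcal E$ are conjugate, so all the $\alpha_e$ are conjugate to a fixed $\varphi=\alpha_{e_0}$. Choose an isomorphism $\chi:W\to W\otimes W$ carrying $e_0$ to $e_0\otimes e_0$. Then
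$$\varphi^2=\varphi_x,\qquad x=\theta(1\otimes\theta)(\chi\otimes1)\theta^{-1}.$$
By Lemma 6, $\varphi$ is $p$-admissible.

Proposition 3 gives a finitely presented group $\Gamma\supset H$ and a homomorphism $\rho:\Gamma\to Q$ with
$$\rho(h)=1+\iota(h-1)\qquad(h\in H),$$
where $\iota=j_{e_0}(1)$ is a nonzero idempotent. The support of $\rho(\gamma)$ lies in the ball of radius $C|\gamma|_\Gamma$ of $H$. So $H$ is undistorted in $\Gamma$, and so is a $\mathbb Z^2$ in its retract $B$. Theorem 4 and Lemma 1 give ${\rm Area}(pz)=O(|z|_1^2)$ and $\mathbb RFA_\Gamma\simeq n^2$.

*2) Transfer of fillings to $H$.* Let $X_H,X_\Gamma$ be the Cayley complexes of finite presentations. For $H$ we use one as in Lemma 7, and we include its generators among those of $\Gamma$. Let $\varepsilon:E[H]\to E$ be the augmentation. The complex $D_*=E\otimes C_*(X_H)$ is a left $E[H]$-module and a right $E$-module. So $\Gamma$ acts on it by
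$$\gamma\cdot z=\rho(\gamma)\,z\,\varepsilon(\rho(\gamma))^{-1}.$$

We construct an equivariant chain map $\Theta:C_*(X_\Gamma)\to D_*$.

- Send the vertex $1$ to $1\in E[H]=D_0$.
- For a generator $a$, the element $a\cdot1-1$ has augmentation zero. Choose $\Theta(I_a)$ with this boundary. If $a$ is a generator of $H$, choose $\Theta(I_a)=\iota I_a$.
- Extend over the $2$-cells, using $H_1(D_*)=0$.

For $h\in H$ we have $\rho(h)\iota=\iota h$ and $\varepsilon(\rho(h))=1$. Hence $\Theta(I_w)=\iota I_w$ for every word $w$ in the generators of $H$. Moreover, $\Theta$ sends a cell based at $\gamma$ into the ball of radius $C(1+|\gamma|_\Gamma)$.

Let $w$ be a relation of $H$ of length $n\ge1$, and let $b$ be a minimal integer filling of $I_w$ in $X_\Gamma$. Each component of its support meets the loop, since otherwise it would be a cycle and could be removed. So $b$ lies within distance $n+C\,FA_\Gamma(n)$ of $1$.

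Apply to $\Theta(b)$ a linear form $E\to\mathbb F_p$ which sends $\iota$ to $1$. The result is a filling of $I_w$ over $\mathbb F_p$ in $X_H$. Counting the cells of a ball, it involves at most $\exp\big(C(n+FA_\Gamma(n))\big)$ cells.

*3) Conclusion.* Take $w=sus^{-1}u^{-1}$, where $u$ represents $k\in K$. If $FA_\Gamma$ had a recursive bound, Lemma 7 would bound $|k|_K$ recursively in terms of $|u|$. Since the word problem of $B$ is solvable, membership in $K$ would be decidable. This is a contradiction. ∎

## 7. Exponents of homological Dehn functions

**Proof of Theorem 3.** Put $\lambda=\kappa-1>2$. We use the following theorem of Olshanskii [Ol2]. Consider a symmetric subadditive function from a group to $\mathbb N$, vanishing only at $1$, whose balls grow at most exponentially. Then it is, up to multiplicative constants, the restriction of the word length of a finitely generated overgroup.

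Apply this to $N\mapsto\lceil|N|^{1/\lambda}\rceil$ on $\mathbb Z$, and then apply Theorem 1. We obtain a group $\Gamma$ of type $FP_\infty$, with $FA_\Gamma\simeq n^2$, and a generator $k$ such that $|k^N|_\Gamma$ is comparable to $|N|^{1/\lambda}$. The HNN extension
$$\Gamma'=\langle\Gamma,s\mid[s,k]=1\rangle$$
is also of type $FP_\infty$.

Let $u_N$ be a geodesic word for $k^N$ in $\Gamma$. For $N=\lfloor n^\lambda\rfloor$, the relation $s^nu_Ns^{-n}u_N^{-1}$ has length $O(n)$. By Lemma 7 its area is at least $nN$. So $FA_{\Gamma'}\succeq n^\kappa$.

For the upper bound, put $a(N)={\rm Area}(I_{u_N}-I_{k^N})$. For $N\ge2$, the quadratic inequality in $\Gamma$ gives
$$a(N)\le a(\lfloor N/2\rfloor)+a(\lceil N/2\rceil)+CN^{2/\lambda}.$$
Since $2/\lambda<1$, we get $a(N)=O(N)$, and likewise for negative powers. Thus if a word $u$ of length $\le n$ in the generators of $\Gamma$ represents a power of $k$, the cycle $I_{s^{\pm1}us^{\mp1}}-I_u$ has area $O(n^2+n^\lambda)=O(n^\lambda)$.

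By Britton's lemma, any relation of $\Gamma'$ which involves $s$ contains such a subword $s^{\pm1}us^{\mp1}$. Starting from a relation of length $n$, we delete the letters $s^{\pm1}$ in at most $n/2$ steps, each of area $O(n^\lambda)$. What remains is a relation of $\Gamma$, of area $O(n^2)$. Hence $FA_{\Gamma'}\preceq n^{\lambda+1}=n^\kappa$. ∎
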